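\documentclass[oneside,11pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^3}
\newcommand{\A}{\mathbf A}
\newcommand{\E}{\mathbf E}
\newcommand{\B}{\mathbf B}
\newcommand{\D}{\mathrm D}
\newcommand{\bD}{\mathbf D}
\newcommand{\T}{\mathcal T}
\newcommand{\la}{\lesssim}
\newcommand{\dd}{\mathsf d}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title[Yang--Mills Fields on Anti-de Sitter Space]{Global Well-Posedness of the Yang--Mills Equations on Anti-de Sitter Space}
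\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Yang--Mills equations on four-dimensional anti-de Sitter space are globally well-posed for finite energy data of any size. This holds for every compact gauge group and for the whole family of invariant reflecting boundary conditions joining the Dirichlet and Neumann conditions. Solutions are unique up to gauge in the energy class and conserve energy, and smooth compatible data give solutions which stay smooth up to the conformal boundary. This proves a well-posedness conjecture of Wald and Wang. The proof combines a doubling of the spacetime, an endpoint Strichartz estimate obtained by conformal patching, and estimates for a harmonic boundary layer in the potential. It does not use null structure.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

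This paper concerns the large data initial-boundary value problem for the Yang--Mills equations
\begin{equation}\label{YM}
\D^bF_{ab}=0,\qquad F_{ab}=\nabla_aA_b-\nabla_bA_a+[A_a,A_b],
\end{equation}
on the universal cover $\mathrm{AdS}_4$ of anti-de Sitter space. The potential $A$ takes values in the Lie algebra $\mathfrak g$ of a compact group $G$, and $\D_a=\nabla_a+[A_a,\cdot\,]$. The conformal boundary $\mathscr I$ of $\mathrm{AdS}_4$ is timelike, so the evolution is determined only after a boundary condition is chosen. We impose
\begin{equation}\label{BC}
\iota_{\mathscr I}^*\big(\cos\theta\,F+\sin\theta\,{*F}\big)=0,\qquad \theta\in[0,\pi).
\end{equation}
These conditions are local, gauge invariant, invariant under the identity component of the isometry group, and allow no energy flux through $\mathscr I$. The value $\theta=0$ gives the standard (Dirichlet) condition and $\theta=\pi/2$ the Neumann condition.

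Without a boundary the global theory is classical. On Minkowski space, global regularity is due to Eardley and Moncrief \cite{EM}. Finite energy well-posedness is due to Klainerman and Machedon \cite{KM95}, with later proofs by Oh \cite{Oh} and Oh--Tataru \cite{OT}; all three use null form estimates. The conformal method goes back to Choquet-Bruhat and Christodoulou \cite{CBC}, and global regularity on globally hyperbolic spacetimes to Chru\'sciel and Shatah \cite{CS}. Recently Nicolas and Taujanskas \cite{NT}, building on \cite{Tau}, constructed finite energy Maxwell-scalar fields on the Einstein cylinder $\R\times\Sp$. They cover a strip of the cylinder by two conformal copies of Minkowski space, localize the data, and change the foliation.

On $\mathrm{AdS}_4$, reflecting conditions for linear fields were studied by Avis--Isham--Storey \cite{AIS}, Breitenlohner--Freedman \cite{BF} and Ishibashi--Wald \cite{IW}, and dissipative ones by Holzegel--Luk--Smulevici--Warnick \cite{HLSW}. Choquet-Bruhat \cite{CB} constructed global Yang--Mills fields on $\mathrm{AdS}_4$ by conformal methods. Local existence with boundary conditions is known for more regular Yang--Mills fields in bounded domains of $\R^3$ \cite{SS,TS}, for the spherically symmetric Einstein--Yang--Mills system \cite{LVK}, and for the gravitational analogue of \eqref{BC} \cite{Sou}. Wald and Wang \cite[(83)]{WW} recently singled out the family \eqref{BC}, which they write as $n^b(F_{ab}+\alpha\,{*F}_{ab})=0$, where $\alpha=\pm\cot\theta$ according to orientation. They conjectured that it gives a well-posed and stable Yang--Mills evolution for every $\alpha\in\R\cup\{\infty\}$.

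The space $\mathrm{AdS}_4$ is conformal to half of $\R\times\Sp$. For $\theta=\pi/2$, an even reflection of $A$ therefore removes the boundary. For Maxwell fields every other $\theta$ reduces to this one by a duality rotation. For non-abelian $G$, however, neither a duality rotation nor an odd reflection of $A$ is a symmetry, so the boundary cannot be removed in this way, even in the Dirichlet case. There is also no decay to exploit.

Our \textbf{main result} is that \eqref{YM}--\eqref{BC} is globally well-posed at finite energy for all $G$ and $\theta$ (Theorem \ref{main}), and that smooth solutions never become singular (Theorem \ref{smooth}). The conserved energy controls the solution, modulo gauge, uniformly in time, so the vacuum is stable in the energy norm. This proves the conjecture of Wald and Wang, with stability understood in this sense. For non-abelian $G$ and $\theta\neq\pi/2$ we know of no earlier global well-posedness theorem without symmetry, even for small smooth data.

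\section{Overview of the Method}

One step of our proof uses the conformal patching of \cite{NT}, with one change. There the object being patched is a nonlinear solution, supplied by a theorem on Minkowski space. We have no such theorem for \eqref{BC}. We patch a linear estimate instead, chosen so that it loses nothing under the change of foliation. There are five steps.

\subsection*{Step 1. Doubling and gauge fixing}
We extend the potential evenly across $\mathscr I$ and the duality-rotated curvature in \eqref{BC} oddly. The result is not a Yang--Mills field. The extended rotated curvature does, however, solve the covariant Maxwell equations on $\R\times\Sp$ with no source on $\mathscr I$. We use a relaxed Coulomb gauge, which exists on strips whose width depends only on the energy (Section \ref{sec:system}).

\subsection*{Step 2. Conformal patching}
The $L^2L^\infty$ Strichartz estimate fails in three dimensions \cite{KM93}. Joly, M\'etivier and Rauch \cite{JMR} showed that on Minkowski space it fails by at most $(\log N)^{1/2}$ at frequencies below $N$. We prove this in a form which refers to no foliation, and transfer it to the cylinder using two antipodal Minkowski patches (Section \ref{sec:patch}).

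\subsection*{Step 3. The boundary layer}
For $\theta\ne\pi/2$ the potential contains a harmonic function determined by boundary values of waves, and this term is as rough as the waves themselves. We show that it obeys the same spacetime estimates (Section \ref{sec:layer}).

\subsection*{Step 4. Logarithmic time intervals}
On intervals of length about $1/\log N$, the part of any finite energy solution at frequencies below $N$ obeys linear estimates. Iterating costs a factor $N^{C\tau}$, while the remaining part has size $N^{-1/3}$. This gives uniqueness and continuous dependence (Section \ref{sec:nonlinear}). Arguments of this kind originate with Yudovich \cite{Yud}; for dispersive equations see \cite{JMR,BGT}.

\subsection*{Step 5. Existence and iteration}
We construct solutions on a strip from a gauge invariant regularization, which preserves the constraints exactly, and iterate. The estimates of Step 4 also propagate smoothness (Section \ref{sec:solution}).

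\section{Notation}

We regard $\Sp$ as the unit sphere of $\R^4$, with polar coordinates $(\zeta,\omega)$ such that $x_4=\cos\zeta$, and set
\[
\Sigma=\{x_4\ge0\},\qquad \Gamma=\partial\Sigma,\qquad \nu=\nabla x_4|_\Gamma,\qquad \sigma=\operatorname{sgn}x_4 .
\]
The surface measure of $\Gamma$ is $\delta_\Gamma$. The Killing fields $Z_1,Z_2,Z_3$ generate the rotations of $(x_1,x_2,x_3)$. From now on $\nabla$, $\dv$, $\curl$ and $\Delta$ refer to $\Sp$, and vector fields are identified with 1-forms. A tensor is \emph{even} or \emph{odd} according to its sign under pullback by $x_4\mapsto-x_4$. Thus $\curl$ reverses parity.

We take $G$ to be a group of unitary matrices and fix an invariant inner product on $\mathfrak g$. The spatial $L^2$ pairing is $\langle\cdot,\cdot\rangle$, and $\|\cdot\|_p$ is the spatial $L^p$ norm. In mixed norms such as $L^qL^p$ the time variable comes first. We write $[X\times Y]_i=\varepsilon_{ijk}[X^j,Y^k]$ and $[X\cdot Y]=[X^j,Y_j]$. For a potential $A=A_0\,d\tau+\A$ we put
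\[
\D_0=\partial_\tau+[A_0,\cdot\,],\quad \bD=\nabla+[\A,\cdot\,],\quad \curl_A=\curl+[\A\times\cdot\,],\quad \dv_A=\dv+[\A\cdot\,\cdot\,].
\]
Minkowskian quantities carry a tilde. For a wave $\phi$ we write $\|\phi[0]\|_{(s)}=\|\phi(0)\|_{H^s}+\|\partial_\tau\phi(0)\|_{H^{s-1}}$, and likewise on Minkowski space. All constants may depend on $G$.

\section{Preliminaries}

\subsection{Sobolev spaces and the Hodge decomposition}
We write $H^{s,p}$ for the Bessel potential spaces on $\Sp$. For $N\ge e$, let $P_{\le N}$ be a smooth spectral cutoff of the Hodge Laplacian, equal to $1$ at frequencies below $N$ and to $0$ above $2N$. Let $P_{>N}=1-P_{\le N}$, and let $P_M$ denote smooth dyadic pieces. These operators preserve parity and commute with $\nabla$ on functions, with $\dv$ and with $\curl$. They are uniformly bounded on $L^p$ and satisfy the usual Bernstein and Littlewood--Paley inequalities. In particular,
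\begin{equation}\label{bern}
(\log N)^{-1}\|P_{\le N}r\|_\infty+\|P_{\le N}r\|_{H^{1/3,6}}+N^{1/2}\|P_{>N}r\|_6\la\|r\|_{W^{1,3}} .
\end{equation}
We let $\Delta^{-1}$ annihilate constants, and define
\[
X^{\cf}=\nabla\Delta^{-1}\dv X,\qquad \mathbb PX=X-X^{\cf},\qquad K=\curl^{-1}\mathbb P .
\]
As $\Sp$ has no harmonic 1-forms, $K$ is a well-defined pseudodifferential operator of order $-1$, and $K\curl=\curl K=\mathbb P$.

\subsection{Product estimates}
We use the following estimates on $\Sp$:
\begin{align}
\|\sigma z\|_{H^s}&\la\|z\|_{H^s}\qquad(|s|<\tfrac12),\label{sgn}\\
\|bz\|_{H^{1/3}}&\la\|b\|_\infty\|z\|_{H^{1/3}}+\|b\|_{H^{1/3,6}}\|z\|_3,\label{KP}\\
\|bz\|_{H^{-1}}&\la\|b\|_{H^1}\|z\|_{H^{-1/2}}.\label{prod}
\end{align}
For the first see \cite{Str}. The second is the fractional Leibniz rule \cite[Ch.~2]{Tay}. The third is dual to $H^1\cdot H^1\subset W^{1,3/2}\subset H^{1/2}$.

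\subsection{Linear waves}
Let $\Lambda=(1-\Delta)^{1/2}$ on functions; its eigenvalues are the positive integers. A \emph{conformal wave} is a solution of $(\partial_\tau^2+\Lambda^2)\phi=0$. On unit time intervals such waves satisfy the Strichartz estimates \cite{Kap,MSS}
\begin{equation}\label{str}
\|\phi\|_{L^qL^p}\la\|\phi[0]\|_{(2/q)},\qquad \tfrac1q+\tfrac1p=\tfrac12,\quad q>2 .
\end{equation}
For a vector field $w$, let $w_k=w\cdot\nabla x_k$, $k=1,\dots,4$, be its Cartesian components. Suppose $\dv w=0$. Then $\curl^2w=-\nabla^j\nabla_jw+2w$, and the Hessian of $x_k$ is $-x_k$ times the metric. Hence
\begin{equation}\label{comp}
(\curl^2w)_k=\Lambda^2w_k .
\end{equation}
So the Cartesian components of $e^{i\tau\curl}w$ are conformal waves, and \eqref{str} applies to them.

\subsection{Conformal embeddings}
Up to a constant, the metric of $\mathrm{AdS}_4$ is $x_4^{-2}(d\tau^2-g_{\Sp})$ on $\R\times\{x_4>0\}$. Equation \eqref{YM} and the Hodge star on 2-forms are conformally invariant. We therefore work on $\R\times\Sigma$, with $\mathscr I=\R\times\Gamma$. All bundles over $\Sigma$ are trivial.

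Minkowski space $\mathbb M$ is identified with $\{|\tau|+\zeta<\pi\}$ by $t\pm|x|=\tan\frac{\tau\pm\zeta}2$. The conformal factor is $\Omega=\cos\tau+\cos\zeta$. In this region $\phi$ is a conformal wave if and only if $\tilde\phi=\Omega\phi$ solves the flat wave equation.

\section{The Yang--Mills System}\label{sec:system}

\subsection{Time slicing and duality rotation}
The electric field, magnetic field and energy are
\[
\E=\partial_\tau\A-\bD A_0,\qquad \B=\curl\A+\tfrac12[\A\times\A],\qquad \mathscr E=\tfrac12\int_\Sigma|\E|^2+|\B|^2 .
\]
Define real fields $U,V$ by
\[
\psi=U+iV=e^{-i\theta}(\E+i\B).
\]
We orient spacetime so that $U$ and $V$ are the electric and magnetic parts of $\cos\theta\,F+\sin\theta\,{*F}$. Then \eqref{YM}, the Bianchi identity and \eqref{BC} become
\begin{gather}
\D_0\psi=i\curl_A\psi,\qquad \dv_A\psi=0,\label{psi}\\
U\times\nu=0,\qquad V\cdot\nu=0\qquad\text{on }\Gamma.\label{bc}
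\end{gather}
Gauge transformations act by $A^g=g^{-1}Ag+g^{-1}dg$ and $\psi^g=g^{-1}\psi g$. Time reversal replaces $\theta$ by $-\theta$ modulo $\pi$.

\subsection{Finite energy solutions}
Let $I$ be an interval. A potential on $I\times\Sigma$ is \emph{admissible} if, on compact subintervals, $A\in L^\infty H^1$ and $\partial_\tau\A\in L^\infty L^2$. A gauge transformation is admissible if, on compact subintervals, $g\in L^\infty H^2$ and $\partial_\tau g\in L^\infty H^1$. Admissible gauge transformations preserve admissible potentials. By mollification, the Bianchi identity holds for such potentials in the sense of distributions.

The weak form of \eqref{psi}--\eqref{bc} is
\begin{align}
\int_I\langle V,\D_0\varphi\rangle+\langle U,\curl_A\varphi\rangle\,d\tau&=0,&\langle V,\bD\xi\rangle&=0,\label{W1}\\
\int_I\langle U,\D_0\varphi\rangle-\langle V,\curl_A\varphi\rangle\,d\tau&=0,&\langle U,\bD\xi\rangle&=0.\label{W2}
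\end{align}
Here the vector field $\varphi(\tau,x)$ and the function $\xi(x)$ are $\mathfrak g$-valued and smooth up to $\Gamma$, and $\varphi$ has compact support in the interior of $I$. In \eqref{W2}, but not in \eqref{W1}, they must vanish near $\Gamma$.

\begin{definition}
A \emph{finite energy solution} is an admissible potential satisfying \eqref{W1}--\eqref{W2}. \emph{Finite energy data} are pairs $(\mathbf a,\mathbf e)\in H^1(\Sigma)\times L^2(\Sigma)$ which, in the role of $(\A,\E)$, satisfy the two constraints on the right of \eqref{W1}--\eqref{W2}.
\end{definition}

By density one may use $\varphi\in W^{1,1}H^1$ and $\xi\in H^1$, with $H^1_0$ in place of $H^1$ for \eqref{W2}. The definition is therefore gauge invariant. For a solution, $(\A,\E)$ is weakly continuous in $H^1\times L^2$, and its value at every time is a set of finite energy data.

\subsection{Doubling}
We always extend $A_0$, $\A$ and $V$ evenly to $\Sp$, and $U$ oddly. The extensions of $A_0$ and of the tangential part of $\A$ do not jump across $\Gamma$. So the curvature of the extended potential has no singular part. It consists of the even extension of $\E$ and the odd extension of $\B$, that is,
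\begin{equation}\label{EB}
\E=\cos\theta\,\sigma U-\sin\theta\,V,\qquad \B=\sin\theta\,U+\cos\theta\,\sigma V\qquad\text{on }\Sp .
\end{equation}

\begin{lemma}\label{double}
The extension of a finite energy solution satisfies \eqref{psi} on $I\times\Sp$ in the sense of distributions.
\end{lemma}

\begin{proof}
The equations for $\D_0V$ and $\dv_AV$ are even. It suffices to test them against even fields, and then they follow from \eqref{W1}. The equations for $\D_0U$ and $\dv_AU$ are odd. If $\varphi$ and $\xi$ are smooth and odd, then $\nabla x_4\times\varphi$ and $\xi$ are $O(|x_4|)$. Multiply $\varphi$ and $\xi$ by $\chi(x_4/\epsilon)$, where $\chi$ vanishes near $0$ and equals $1$ on $[1,\infty)$, and apply \eqref{W2}. In the terms containing $\chi'$, the fields $U$ and $V$ are paired with uniformly bounded functions supported in $\{x_4\le\epsilon\}$. These terms vanish as $\epsilon\to0$.
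\end{proof}

\subsection{Gauge fixing}
We use two results of Uhlenbeck \cite{Uhl}. The first follows by contradiction from her weak compactness theorem, proved for manifolds with boundary in \cite[Theorem A]{Weh}. The second is her gauge theorem on a ball.

\begin{theorem}[Uhlenbeck]\label{uhl}
Let $\mathbf a\in H^1(\Sigma)$ have magnetic field $\B$ with $\|\B\|_2\le R$. Then there is $g\in H^2(\Sigma;G)$ with $\|\mathbf a^g\|_{H^1}\le C(R)$. If $R$ is small, one may take $C(R)\la R$.
\end{theorem}

Call $\mathbf a$ \emph{$R$-prepared} if its even extension satisfies $\|\mathbf a\|_{H^1(\Sp)}+\|\dv\mathbf a\|_{L^6(\Sp)}\le R$.

\begin{lemma}\label{prep}
If $\|\mathbf a\|_{H^1(\Sigma)}\le R$, there is $g\in H^2(\Sigma;G)$ such that $\mathbf a^g$ is $C(R)$-prepared. For fixed $R$, the map $\mathbf a\mapsto g$ is continuous from $H^1$ to $H^2$.
\end{lemma}

\begin{proof}
The even extension of $\mathbf a$ lies in $L^6(\Sp)$. Write $\mathbf a^{\exp\chi}=\mathbf a+\nabla\chi+Q(\chi)$. We solve
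\[
\chi=-\Delta^{-1}P_{>M}\dv\big(\mathbf a+Q(\chi)\big)
\]
for even $\chi$, in the norm $\|\chi\|_*=\|\nabla\chi\|_6+M^{1/2}\|\chi\|_\infty$. By Bernstein's inequality, $\|\Delta^{-1}P_{>M}\dv X\|_*\la\|X\|_6$ uniformly in $M$. Also $Q(0)=0$, and on a ball $\|\chi\|_*\la R$ we have
\[
\|Q(\chi)-Q(\chi')\|_6\le C(R)M^{-1/2}\|\chi-\chi'\|_* .
\]
For large $M=M(R)$ the contraction principle gives a solution, which depends continuously on $\mathbf a$.

Let $g=\exp\chi$. Then $\mathbf a^g$ is bounded in $L^6$, and so is $\dv\mathbf a^g=P_{\le M}\dv(\mathbf a+Q(\chi))$. Moreover $\curl\mathbf a^g=g^{-1}\B g-\frac12[\mathbf a^g\times\mathbf a^g]$ is bounded in $L^2$. Hence $\mathbf a^g$ is bounded in $H^1(\Sp)$, and is continuous in $\mathbf a$ in that norm. The assertions about $g$ follow from $\nabla g=g\mathbf a^g-\mathbf ag$.
\end{proof}

For a parameter $\mu\ge1$, our gauge condition on $\Sp$ is
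\begin{equation}\label{gauge}
\partial_\tau\dv\A=\mu^2A_0 .
\end{equation}
Equivalently, $L_\A A_0=\dv\E$, where $L_\A\xi=\mu^2\xi-\Delta\xi-\dv[\A,\xi]$.

\begin{lemma}\label{strip}
For every $R$ there are $\mu\ge1$, $T\in(0,1]$ and $C$ with the following property. Let $A$ be an admissible potential, not necessarily a solution, on $[0,T']\times\Sigma$ with $T'\le T$. Suppose that $\|\psi\|_{L^\infty L^2}\le R$ and that $\A(0)$ is $R$-prepared. Then, after an admissible gauge transformation with $g(0)=1$, condition \eqref{gauge} holds and
\begin{gather}
\|A\|_{L^\infty H^1(\Sp)}+\|\partial_\tau\A\|_{L^\infty L^2}+\|\dv\A\|_{L^\infty L^6}\le C,\label{bounds}\\
\langle L_\A\xi,\xi\rangle\ge\tfrac12\|\xi\|_{H^1}^2\qquad\text{for all }\xi\in H^1(\Sp).\label{coer}
\end{gather}
\end{lemma}

\begin{proof}
We have
\[
|\langle[\A,\xi],\nabla\xi\rangle|\la\mu^{-1/4}\|\A\|_4\big(\|\nabla\xi\|_2^2+\mu^2\|\xi\|_2^2\big).
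\]
Choose $\mu=\mu(R)$ so that \eqref{coer} holds for all potentials within $L^4$ distance $1$ of $\A(0)$. For such potentials in $H^1$, the bound $\|\dv[\A,\xi]\|_2\la\|\A\|_{H^1}\|\xi\|_{H^{7/4}}$ shows that $L_\A:H^2\to L^2$ is an injective compact perturbation of an isomorphism. It is thus invertible. By interpolation, its inverse is bounded in terms of $\mu$ and $\|\A\|_{H^1}$.

Suppose first that the extended potential has bounded spatial frequency. We solve
\[
\partial_\tau g=g\,L_{\A^g}^{-1}\dv(g^{-1}\E g)-A_0g,\qquad g(0)=1,
\]
in the Hilbert Lie group $H^2(\Sp;G)$. The right side is locally Lipschitz in $g$, and bounded and measurable in $\tau$. So there is a unique local solution, which is even, and $A^g$ satisfies \eqref{gauge}.

As long as $\|\A^g(\tau)-\A(0)\|_4\le1$, we bound the following quantities in turn by $C(R)$:
\begin{itemize}
\item $\|A_0^g\|_{H^1}$, by \eqref{coer};
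\item $\|\partial_\tau\A^g\|_2$ and $\|\curl\A^g\|_2$, by the definitions of $\E$ and $\B$;
\item $\|\dv\A^g\|_6$, by \eqref{gauge}, and hence $\|\A^g\|_{H^1}$.
\end{itemize}
Interpolation gives $\|\A^g(\tau)-\A(0)\|_4\le C(R)\tau^{1/4}$, which is at most $\frac12$ for $\tau\le T(R)$. The identity $\nabla g=g\A^g-\A g$ and the differential equation keep $g$ and $\partial_\tau g$ bounded in $H^2$. So $g$ exists on all of $[0,T']$.

In general we apply this to $P_{\le M}A$. The essential range of $A(\tau)$ is relatively compact in $L^4(\Sp)$. Therefore the curvature of $P_{\le M}A$ differs from $P_{\le M}(\E,\B)$ by $o(1)$ in $L^\infty L^2$, and for large $M$ the hypotheses hold with a fixed multiple of $R$. Let $g_M$ be the resulting transformations. The identity $dg=gA^g-Ag$ bounds $dg_M$ in $L^\infty L^6$, so a subsequence converges uniformly, and the transformed potentials converge weakly-$*$. The properties \eqref{gauge}--\eqref{coer} pass to the limit. The same identity shows that the limit $g$ is admissible on $\Sigma$.
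\end{proof}

We call a potential \emph{$R$-normalized} if $\|\psi\|_{L^\infty L^2}\le R$ and \eqref{gauge}--\eqref{coer} hold with the constants of Lemma \ref{strip}.

\section{Main Result}

Let $G$ be any compact Lie group and let $\theta\in[0,\pi)$.

\begin{theorem}\label{main}
Let $(\mathbf a,\mathbf e)$ be finite energy data for \eqref{YM}--\eqref{BC}.
\begin{enumerate}
\item[(i)] There is a finite energy solution on $\R\times\Sigma$ with these data such that
\[
(\A,\E)\in\mathcal C^0\big(\R;H^1(\Sigma)\times L^2(\Sigma)\big),\qquad \mathscr E(\tau)=\mathscr E(0)\quad\text{for all }\tau .
\]
\item[(ii)] Any two finite energy solutions with these data, on an interval containing $0$, differ by an admissible gauge transformation with $g(0)=1$.
\item[(iii)] If finite energy data $(\mathbf a_k,\mathbf e_k)$ converge to $(\mathbf a,\mathbf e)$ in $H^1\times L^2$, the solutions in (i) can be chosen so that $(\A_k,\E_k)\to(\A,\E)$ in $H^1\times L^2$, locally uniformly in time.
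\item[(iv)] For every $\tau$ there is $g_\tau\in H^2(\Sigma;G)$ with $\|\A(\tau)^{g_\tau}\|_{H^1}+\|\E(\tau)\|_2\le C(\mathscr E(0))$. For small energy, $C(\mathscr E(0))\la\mathscr E(0)^{1/2}$.
\end{enumerate}
\end{theorem}

Finite energy data which are smooth up to $\Gamma$ determine a formal power series solution in $\tau$ in the temporal gauge $A_0=0$. We call the data \emph{compatible} if this series satisfies \eqref{bc}. This condition is necessary for a smooth solution to exist.

\begin{theorem}\label{smooth}
Smooth compatible data give rise to a unique solution $A\in\mathcal C^\infty(\R\times\Sigma)$ of \eqref{YM}--\eqref{BC} in the temporal gauge. The gauge invariant quantity $X=e+\|\D_0\psi\|_2$ satisfies $\|\bD\E\|_2+\|\bD\B\|_2\le CX$ and
\begin{equation}\label{growth}
\sqrt{\log X(\tau)}\le\sqrt{\log X(0)}+C(1+|\tau|),
\end{equation}
where $C$ depends only on the energy.
\end{theorem}

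\begin{remark}
Uniqueness in Theorem \ref{main} is unconditional: no spacetime integrability or energy inequality is assumed. We do not claim that higher norms are bounded uniformly in time, or that \eqref{growth} is sharp. Wald and Wang also conjecture that \eqref{BC} exhausts the invariant boundary conditions admitting a phase space. We do not address that classification question.
\end{remark}

\section{Conformal Patching of the Endpoint Estimate}\label{sec:patch}

\subsection{An estimate independent of the foliation}
The next lemma is a version of the limiting Strichartz estimate of \cite{JMR}.

\begin{lemma}\label{mink}
Let $\tilde\phi$ solve the wave equation on $\mathbb M$ with data in $\mathcal C_c^\infty$. Let $\gamma:[0,1]\to\mathbb M$ be measurable, with $|\gamma(\tau)-\gamma(\tau')|\ge c|\tau-\tau'|$ in the Euclidean norm of $\R^4$. Then for $0<\rho\le\frac12$,
\[
\|\tilde\phi\circ\gamma\|_{L^2(0,1)}\la_c|\log\rho|^{1/2}\|\tilde\phi[0]\|_{(1)}+\rho^{1/2}\|\tilde\phi[0]\|_{(2)} .
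\]
\end{lemma}

\begin{proof}
Let $\eta_\rho\ge0$ be a radial mollifier on $\R^3$ supported in $\{|x|\le\rho\}$. Morrey's inequality and conservation of energy give
\[
|\tilde\phi-\eta_\rho*\tilde\phi|\la\rho^{1/2}\sup_t\|\nabla_x\tilde\phi(t)\|_6\la\rho^{1/2}\|\tilde\phi[0]\|_{(2)} .
\]
Let $S:\dot H^1\times L^2\to L^2(0,1)$ send the data to $(\eta_\rho*\tilde\phi)\circ\gamma$. The kernel of $SS^*$ is $k(\gamma(\tau)-\gamma(\tau'))$, where
\[
k(t,\cdot)=\eta_\rho*\eta_\rho*\mathscr F^{-1}\frac{\cos t|\xi|}{|\xi|^2}=\eta_\rho*\eta_\rho*\frac{\mathbf 1_{|x|>|t|}}{4\pi|x|}.
\]
Since $\mathbf 1_{|x|>|t|}|x|^{-1}\le2(|t|+|x|)^{-1}$, we have $0\le k(t,x)\la(\rho+|t|+|x|)^{-1}$. The kernel of $SS^*$ is thus $O((\rho+c|\tau-\tau'|)^{-1})$, and Schur's test gives $\|SS^*\|\la_c|\log\rho|$.
\end{proof}

\subsection{Two copies of Minkowski space}

\begin{lemma}\label{endpoint}
If $\phi$ is a conformal wave with $\Lambda$-spectrum in $[1,2N]$, then
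\[
\|\phi\|_{L^2([0,1];L^\infty(\Sp))}\la(\log N)^{1/2}\|\phi[0]\|_{(1)} .
\]
\end{lemma}

\begin{proof}
The strip $[0,1]\times\Sp$ is the union of $\mathcal R=[0,1]\times\Sigma$ and its antipodal image. These are compact subsets of $\mathbb M$ and of the antipodal copy of $\mathbb M$, respectively. By symmetry it suffices to treat $\mathcal R$.

Multiply the data of $\phi$ by a cutoff which equals $1$ for $\zeta\le\frac\pi2+1$ and $0$ for $\zeta\ge3$. By finite speed of propagation this does not change $\phi$ on $\mathcal R$. The corresponding Minkowskian wave $\tilde\phi$ has data supported in a fixed ball, and $\|\tilde\phi[0]\|_{(s)}\la\|\phi[0]\|_{(s)}$ for $s=1,2$.

Choose $x(\tau)\in\Sigma$ measurably so as to maximize $|\phi(\tau,\cdot)|$ over $\Sigma$. Let $\gamma(\tau)\in\mathbb M$ be the point $(\tau,x(\tau))$. On $\mathcal R$ the function $\tau$ is Lipschitz in Minkowskian coordinates, and $\Omega$ is bounded below. Lemma \ref{mink} therefore applies. Take $\rho=N^{-2}$ and use $\|\phi[0]\|_{(2)}\la N\|\phi[0]\|_{(1)}$.
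\end{proof}

\section{Spacetime Estimates for the Linear Potential}\label{sec:layer}

All time intervals in this section have length at most $1$.

\subsection{The boundary layer}
For $b$ of mean zero on $\Gamma$, let $\mathcal Sb=\Delta^{-1}(b\,\delta_\Gamma)$. This function is even and harmonic off $\Gamma$, and its normal derivative from within $\Sigma$ is $b/2$. If $b$ is smooth, $\mathcal Sb$ is therefore smooth on each closed hemisphere. For a function $\phi$ on $\Sp$, define
\[
\mathcal L_j\phi=\mathcal S(Z_j\phi|_\Gamma),\qquad j=1,2,3 .
\]

\begin{lemma}\label{layer}
For smooth conformal waves $\phi$,
\begin{equation}\label{layer6}
\|\mathcal L_j\phi\|_{L^2H^{s,6}}\la\|\phi[0]\|_{(s+2/3)},\qquad s\in\{0,\tfrac13\}.
\end{equation}
If the spectrum of $\phi$ lies in $[1,2N]$, then also $\|\mathcal L_j\phi\|_{L^2L^\infty}\la(\log N)^{1/2}\|\phi[0]\|_{(1)}$.
\end{lemma}

\begin{proof}
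Decompose $L^2(\Sp)=\bigoplus_{0\le\ell<n}\mathcal Y_{n,\ell}$, where $\Lambda=n$ and $-\sum Z_j^2=\ell(\ell+1)$ on $\mathcal Y_{n,\ell}$.

\emph{The endpoint estimate.} The map $b\mapsto(\mathcal Sb)|_\Gamma$ commutes with rotations, so it is a scalar $s_\ell$ on harmonics of degree $\ell\ge1$. By the trace theorem and its dual, it maps $H^{-1/2}(\Gamma)$ to $H^{1/2}(\Gamma)$. Hence $|s_\ell|\la1/\ell$. Let $R_j$ equal $s_\ell Z_j$ on $\mathcal Y_{n,\ell}$, with $s_0=0$. Then $R_j$ is bounded on $L^2(\Sp)$ and commutes with $\Lambda$, and $\mathcal L_j\phi=R_j\phi$ on $\Gamma$. The maximum principle gives $\|\mathcal L_j\phi\|_\infty\le\|R_j\phi\|_\infty$. Now apply Lemma \ref{endpoint} to the conformal wave $R_j\phi$.

For \eqref{layer6} we split $\phi$ into two parts.

\emph{Transversal modes, $\ell(\ell+1)\le n^2/4$.} An element of $\mathcal Y_{n,\ell}$ has the form $Y=y(\zeta)Y_\ell(\omega)/\sin\zeta$, with $y$ real and
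\[
y''+my=0,\qquad m=n^2-\frac{\ell(\ell+1)}{\sin^2\zeta},\qquad y(0)=y(\pi)=0 .
\]
Integration by parts gives $\int y'^2\le n^2\int y^2$. On $[\frac\pi4,\frac{3\pi}4]$ we have $m\ge n^2/2$ and $|m'|\la n^2$, so $H=y'^2+my^2$ satisfies $|H'|\la H$ there. Thus $n^2y(\frac\pi2)^2\la H(\frac\pi2)\la n^2\int y^2$, which means that $\|Y\|_{L^2(\Gamma)}\la\|Y\|_{L^2(\Sp)}$. The functions $e^{\pm in\tau}$ are orthogonal on $[0,2\pi]$, and different degrees $\ell$ are orthogonal on $\Gamma$. For a wave made of transversal modes it follows that
\[
\|\phi\|_{L^2H^{s+1/2}(\Gamma)}\la\|\phi[0]\|_{(s+1/2)} .
\]
Since $s<\frac12$, the Sobolev embedding and the dual trace theorem give
\[
\|\mathcal L_j\phi\|_{H^{s,6}}\la\|\mathcal L_j\phi\|_{H^{s+1}}\la\|Z_j\phi\|_{H^{s-1/2}(\Gamma)}\la\|\phi\|_{H^{s+1/2}(\Gamma)} .
\]
This proves \eqref{layer6} for these modes.

\emph{Glancing modes, $\ell(\ell+1)>n^2/4$.} Write $\phi=\sum_L\phi_L$, where $L$ is dyadic and $\phi_L$ contains the modes with $L\le n<2L$. For a test function $\eta$,
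\[
\langle P_M\mathcal L_j\phi_L,\eta\rangle=\int_\Gamma Z_j\phi_L\;\Delta^{-1}P_M\eta .
\]
The first factor contains only degrees $\ell\gtrsim L$, and the second only degrees $\ell\la M$. So the integral vanishes unless $M\gtrsim L$. The trace inequality $\|z\|_{L^p(\Gamma)}^p\la\|z\|_p^{p-1}\|z\|_{W^{1,p}}$ and Bernstein's inequality give
\[
\|Z_j\phi_L\|_{L^6(\Gamma)}\la L^{7/6}\|\phi_L\|_6,\qquad \|\Delta^{-1}P_M\eta\|_{L^{6/5}(\Gamma)}\la M^{-7/6}\|\eta\|_{6/5} .
\]
Hence $\|P_M\mathcal L_j\phi_L\|_6\la(L/M)^{7/6}\|\phi_L\|_6$. By the Littlewood--Paley inequality and Schur's test,
\[
\|\mathcal L_j\phi\|_{H^{s,6}}^2\la\sum_MM^{2s}\|P_M\mathcal L_j\phi\|_6^2\la\sum_LL^{2s}\|\phi_L\|_6^2 .
\]
Integrate in time and apply \eqref{str} with $(q,p)=(3,6)$ to each $\phi_L$.
\end{proof}

\subsection{The linear potential}
Say that a complex vector field on $\Sp$ is of \emph{field type} if, like $\psi$, it has odd real part and even imaginary part. Say that $w=u+iv$ is of \emph{potential type} if $\dv w=0$, $u$ is even and $v$ is odd. The operator $K$ sends field type to potential type, and $e^{i\tau\curl}$ preserves potential type. For $w$ of potential type, define an even spacetime 1-form, with time and space components
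\begin{equation}\label{T}
\T w=\Big(-\cos\theta\,\Delta^{-1}\dv(\sigma\curl u),\ \ \sin\theta\,u+\cos\theta\,\mathbb P(\sigma v)\Big).
\end{equation}
The map $\T$ is real-linear, and by \eqref{sgn} it is bounded from $H^{2/3}$ to $L^2$. An odd field $v\in H^1$ has zero tangential trace on $\Gamma$. Therefore $\curl(\sigma v)=\sigma\curl v$, and
\begin{equation}\label{odd}
\mathbb P(\sigma v)=K(\sigma\curl v).
\end{equation}

\begin{lemma}\label{free}
Let $w=e^{i\tau\curl}w(0)$ be of potential type. Then, for $s\in\{0,\frac13\}$,
\[
\|\T w\|_{L^2H^{s,6}}\la\|w(0)\|_{H^{s+2/3}},\qquad \|\T P_{\le N}w\|_{L^2L^\infty}\la(\log N)^{1/2}\|w(0)\|_{H^1} .
\]
\end{lemma}

\begin{proof}
By density we may take $w$ smooth. By \eqref{comp}, the components $u_k$ and $v_k$ are conformal waves. The pullback of $u$ to $\Gamma$ is $\sum_{j\le3}u_j\,dx_j$, so $\nu\cdot\curl u=\pm\sum_jZ_ju_j$ on $\Gamma$. Since $\dv(\sigma\curl u)=2(\nu\cdot\curl u)\delta_\Gamma$, the time component of $\T w$ is $\mp2\cos\theta\sum_j\mathcal L_ju_j$. Lemma \ref{layer} gives both estimates for it. The term $\sin\theta\,u$ is covered by \eqref{str} and Lemma \ref{endpoint}.

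On odd fields, $v\mapsto\mathbb P(\sigma v)$ is bounded in $L^6$, and by \eqref{odd} also in $W^{1,6}$. By interpolation it is bounded in $H^{s,6}$, and the first estimate follows from \eqref{str}.

For the second estimate, replace $w$ by $P_{\le N}w$. We have $\mathbb P(\sigma v)=\sigma v-\nabla h$ with $h=2\mathcal S(v_4|_\Gamma)$. By Bochner's formula, $|\nabla h|^2$ is subharmonic in each hemisphere. Its boundary value is $|v_4|^2+4\sum_j|\mathcal L_jv_4|^2$. Hence
\[
\|\mathbb P(\sigma v)\|_\infty\la\|v\|_\infty+\sum_j\|\mathcal L_jv_4\|_\infty,
\]
and Lemmas \ref{endpoint} and \ref{layer} finish the proof.
\end{proof}

On an interval $I=[\tau_0,\tau_1]$, put
\[
\|w\|_{\mathcal Z_N}=(\log N)^{-1/2}\|\T P_{\le N}w\|_{L^2L^\infty}+\|\T P_{\le N}w\|_{L^2H^{1/3,6}}+N^{1/3}\|\T P_{>N}w\|_{L^2L^6}.
\]

\begin{lemma}\label{inhom}
Let $w$ be of potential type and satisfy $(\partial_\tau-i\curl)w=K(f_1+f_2)$ on $I$, with $f_1,f_2$ of field type. Then
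\begin{align}
\|w\|_{L^\infty H^{2/3}}+\|\T w\|_{L^2L^6}&\la\|w(\tau_0)\|_{H^{2/3}}+\|f_1\|_{L^1H^{-1/3}}+\|f_2\|_{L^{6/5}L^{3/2}},\label{I1}\\
\|w\|_{\mathcal Z_N}&\la\|w(\tau_0)\|_{H^1}+\|f_1\|_{L^1L^2}+N^{1/3}\|f_2\|_{L^{6/5}L^{3/2}}.\label{I2}
\end{align}
\end{lemma}

\begin{proof}
We use Duhamel's formula. Lemma \ref{free} and Minkowski's inequality handle the data and $f_1$; for \eqref{I2} we also use $N^{1/3}\|P_{>N}z\|_{H^{2/3}}\la\|z\|_{H^1}$.

For $f_2$, the dual of \eqref{str} with $(q,p)=(6,3)$ gives, on any subinterval,
\[
\Big\|\int e^{-i\tau'\curl}Kf_2(\tau')\,d\tau'\Big\|_{H^{2/3}}\la\|f_2\|_{L^{6/5}L^{3/2}} .
\]
This is the $L^\infty H^{2/3}$ bound. Lemma \ref{free} also gives $\|e^{i\tau\curl}z\|_{\mathcal Z_N}\la N^{1/3}\|z\|_{H^{2/3}}$. So the remaining bounds hold if the Duhamel integral is taken over all of $I$. By the Christ--Kiselev lemma \cite{CK}, an integral operator bounded from $L^p$ to $L^q$ in time, with $p<q$, remains bounded when restricted to $\tau'<\tau$. Since $\frac65<2$, the lemma applies. We use it for smooth $f_2$ and conclude by density.
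\end{proof}

\section{Spacetime Estimates for Finite Energy Solutions}\label{sec:nonlinear}

In this section all solutions are $R$-normalized and extended to $\Sp$, and constants may depend on $R$.

\subsection{Structure of the potential}
Let $w=u+iv=K\psi$. By Lemma \ref{double},
\begin{equation}\label{weq}
(\partial_\tau-i\curl)w=Kf(A,\psi),\qquad f(A,\psi)=i[\A\times\psi]-[A_0,\psi].
\end{equation}
The bilinear expression $f$ is of field type whenever its first argument is real and even and its second is of field type. We also have
\begin{equation}\label{cf}
\psi=\curl w+\psi^{\cf},\qquad \psi^{\cf}=-\nabla\Delta^{-1}[\A\cdot\psi].
\end{equation}
In particular $\|w\|_{H^1}\la1$ and $\|\psi^{\cf}\|_3\la\|\A\|_6\|\psi\|_2\la1$.

\begin{lemma}\label{structure}
We have $A=\T w+r$ with $\|r\|_{L^\infty W^{1,3}}\la1$.
\end{lemma}

\begin{proof}
Insert \eqref{EB} and \eqref{cf} into $\A=K\curl\A+\A^{\cf}$, and use \eqref{odd}. The spatial part of $r$ is
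\begin{equation}\label{rsp}
\mathbf r=K\big(\cos\theta\,\sigma V^{\cf}-\tfrac12[\A\times\A]\big)+\nabla\Delta^{-1}\dv\A .
\end{equation}
Let $\beta$ be the time component of $\T w$, and put $\mathbf q=\cos\theta\,\sigma U^{\cf}-\sin\theta\,V^{\cf}$. By \eqref{EB}, the gauge condition reads
\begin{equation}\label{A0}
L_\A A_0=\dv\E=-\Delta\beta+\dv\mathbf q .
\end{equation}
So $A_0$ has mean zero, and
\[
r_0=A_0-\beta=\mu^2\Delta^{-1}A_0-\Delta^{-1}\dv\big([\A,A_0]+\mathbf q\big).
\]
By \eqref{bounds}, each term in $\mathbf r$ and $r_0$ is an operator of order at most $-1$ applied to a function bounded in $L^3$.
\end{proof}

\subsection{Estimates on logarithmic intervals}
Split $A=A^{\lo}+A^{\hi}$, where
\[
A^{\lo}=\T P_{\le N}w+P_{\le N}r,\qquad A^{\hi}=\T P_{>N}w+P_{>N}r .
\]

\begin{lemma}\label{apriori}
There is $\epsilon_0=\epsilon_0(R)>0$ such that, on any interval $I$ with $|I|\log N\le\epsilon_0$,
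\[
\|A^{\lo}\|_{L^2L^\infty}\la(\log N)^{1/2},\qquad \|A^{\lo}\|_{L^2H^{1/3,6}}\la1,\qquad \|A^{\hi}\|_{L^2L^6}\la N^{-1/3}.
\]
\end{lemma}

\begin{proof}
Let $z=1+\|w\|_{\mathcal Z_N}$. This is finite by \eqref{I2}, because $f(A,\psi)\in L^\infty L^{3/2}$. For $|I|\log N\le1$, Lemma \ref{structure} and \eqref{bern} give the three stated bounds with an extra factor $z$. By H\"older's inequality,
\[
\|f(A^{\lo},\psi)\|_{L^1L^2}\la(|I|\log N)^{1/2}z,\qquad N^{1/3}\|f(A^{\hi},\psi)\|_{L^{6/5}L^{3/2}}\la|I|^{1/3}z .
\]
So \eqref{I2} yields $z\la1+\epsilon_0^{1/3}z$. For small $\epsilon_0$ we obtain $z\la1$.
\end{proof}

\subsection{Differences of solutions}
Let $A$ and $A'$ be two $R$-normalized solutions on the same interval $[0,T']$. Write $\delta A=A-A'$, and similarly for other quantities. Define
\[
\dd(\tau)=\|\delta\psi\|_{H^{-1/3}}+\|\delta\A\|_{H^{2/3}}+\|\dv\delta\A\|_2 .
\]
This function is bounded and continuous, and $\|\delta w\|_{H^{2/3}}\la\dd$.

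\begin{lemma}\label{fixed}
We have $\|\delta r\|_{H^1}\la\dd$ at almost every time. For $\tau\ge\tau_0$,
\begin{equation}\label{dbound}
\dd(\tau)\la\|\delta w(\tau)\|_{H^{2/3}}+\dd(\tau_0)+\int_{\tau_0}^\tau\dd .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{cf}, \eqref{prod} and $L^{6/5}\subset H^{-1}$,
\begin{equation}\label{dcf}
\|\delta\psi^{\cf}\|_2\la\|\delta\A\|_3+\|\delta\psi\|_{H^{-1/2}}\la\dd .
\end{equation}
Also $\|\delta[\A\times\A]\|_2\la\|\delta\A\|_3$, so \eqref{rsp} gives $\|\delta\mathbf r\|_{H^1}\la\dd$. By \eqref{sgn}, $\|\delta\beta\|_{H^{2/3}}\la\dd$. Subtracting the two copies of \eqref{A0} gives
\[
L_\A\,\delta r_0=-\mu^2\delta\beta+\dv\big([\A,\delta\beta]+[\delta\A,A_0']+\delta\mathbf q\big).
\]
The right side is $O(\dd)$ in $H^{-1}$. Hence $\|\delta r_0\|_{H^1}\la\dd$ by \eqref{coer}, and in particular $\|\delta A\|_2\la\dd$.

Now let
\[
\mathsf m=\|\delta\psi\|_{H^{-2}}+\|\delta\A\|_{H^{-2}}+\|\dv\delta\A\|_2 .
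\]
Take differences in \eqref{psi}, in $\partial_\tau\A=\E+\bD A_0$ and in \eqref{gauge}. Using \eqref{sgn}, \eqref{prod} and $L^1\subset H^{-2}$, we find $\mathsf m(\tau)\la\dd(\tau_0)+\int_{\tau_0}^\tau\dd$. Next, \eqref{EB} and \eqref{sgn} give $\|\curl\delta\A\|_{H^{-1/3}}\la\|\delta\psi\|_{H^{-1/3}}+\|\delta\A\|_3$. Together with \eqref{cf} and \eqref{dcf}, this shows that
\[
\dd\la\|\delta w\|_{H^{2/3}}+\|\dv\delta\A\|_2+\|\delta\A\|_{H^{1/2}}+\|\delta\psi\|_{H^{-1/2}} .
\]
By interpolation, the last two terms are at most $\eta\dd+C_\eta\mathsf m$ for any $\eta>0$. This proves \eqref{dbound}.
\end{proof}

\begin{theorem}\label{holder}
There is $T_*=T_*(R)>0$ such that $\dd(\tau)\la\dd(0)^{1/2}$ for $0\le\tau\le\min(T',T_*)$. If $\dd(0)=0$, then $A=A'$ on this interval.
\end{theorem}

\begin{proof}
Let $I=[\tau_0,\tau_1]$ satisfy $|I|\log N\le\epsilon_1\le\epsilon_0$. Set
\[
Y=\sup_I\dd+\|\T\delta w\|_{L^2(I;L^6)},
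\]
which is finite. By \eqref{weq}, the source term for $\delta w$ is $K$ applied to
\[
f(A^{\lo},\delta\psi)+f(A^{\hi},\delta\psi)+f(\delta A,\psi').
\]
By Lemmas \ref{apriori} and \ref{fixed},
\[
\|f(A^{\hi},\delta\psi)\|_{L^{6/5}L^{3/2}}\la N^{-1/3},\qquad \|f(\delta A,\psi')\|_{L^{6/5}L^{3/2}}\la|I|^{1/3}\|\delta A\|_{L^2L^6}\la|I|^{1/3}Y .
\]
For the first term, \eqref{KP} and Lemma \ref{apriori} give, for every test field $z$,
\[
\Big|\int_I\langle f(A^{\lo},\delta\psi),z\rangle\,d\tau\Big|\la Y\Big((\log N)^{1/2}\|z\|_{L^2H^{1/3}}+\|z\|_{L^2L^3}\Big).
\]
By the Hahn--Banach theorem, $f(A^{\lo},\delta\psi)=f_1+f_2$ with
\[
\|f_1\|_{L^2H^{-1/3}}\la(\log N)^{1/2}Y,\qquad \|f_2\|_{L^2L^{3/2}}\la Y .
\]
After projecting, we may assume that $f_1$ and $f_2$ are of field type. H\"older's inequality in time, \eqref{I1} and \eqref{dbound} now give
\[
Y\la\dd(\tau_0)+N^{-1/3}+\epsilon_1^{1/3}Y .
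\]
Fix $\epsilon_1=\epsilon_1(R)$ so that the last term is absorbed. Then
\[
\sup_I\dd+N^{-1/3}\le C_1\big(\dd(\tau_0)+N^{-1/3}\big),
\]
with $C_1\ge2$ independent of $N$. The interval $[0,\tau]$ is covered by at most $1+\epsilon_1^{-1}\tau\log N$ such intervals. Hence
\[
\dd(\tau)\le C_1N^{C_2\tau}\big(\dd(0)+N^{-1/3}\big),\qquad C_2=\epsilon_1^{-1}\log C_1 .
\]
Let $T_*=1/(6C_2)$. If $\dd(0)>0$, take $N=e+\dd(0)^{-3}$ and recall that $\dd(0)\la1$. If $\dd(0)=0$, let $N\to\infty$ and use $\|\delta A\|_2\la\dd$.
\end{proof}

From now on we decrease $T(R)$ so that $T(R)\le T_*(R)$.

\section{Solution on Anti-de Sitter Space}\label{sec:solution}

\subsection{Solution on a strip}
The regularization below is a gauge covariant analogue of the Voigt regularization used for fluids; see for example \cite{CLT}.

\begin{lemma}\label{exist}
Let $(\mathbf a,\mathbf e)$ be finite energy data with $\mathbf a$ $R$-prepared and $\|\psi(0)\|_2\le R$. Then there is an $R$-normalized solution on $[0,T(R)]$ with these data, and $\mathscr E(\tau)\le\mathscr E(0)$ for all $\tau$ in this interval.
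\end{lemma}

\begin{proof}
We work on $\Sigma$. If $\theta\ne0$, let $\kappa=\cot\theta$ and let $\mathcal V$ be the space of $\mathfrak g$-valued $H^1$ vector fields. If $\theta=0$, let $\kappa=0$ and let $\mathcal V$ be the subspace with zero tangential trace.

\emph{Regularized solutions.} For $\A\in\mathbf a+\mathcal V$ with velocity $\E=\partial_\tau\A\in\mathcal V$, consider the Lagrangian
\[
\tfrac12\|\E\|_2^2+\tfrac\epsilon2\|\bD\E\|_2^2-\tfrac12\|\B\|_2^2-\kappa\langle\E,\B\rangle .
\]
It is a continuous polynomial on $H^1\times H^1$. Its Hessian in $\E$ is coercive on $\mathcal V$, uniformly for $\A$ in bounded sets. The Euler--Lagrange equation is therefore an ordinary differential equation in Hilbert space, with a vector field that is Lipschitz on bounded sets. In terms of the momentum
\[
\pi(\varphi)=\langle\E-\kappa\B,\varphi\rangle+\epsilon\langle\bD\E,\bD\varphi\rangle,
\]
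and with $A_0=0$, it states that
\begin{equation}\label{EL}
\frac d{d\tau}\pi(\varphi)=\pi(\D_0\varphi)-\langle\B+\kappa\E,\curl_A\varphi\rangle+\epsilon\langle\bD_j\E,[\varphi^j,\E]\rangle
\end{equation}
for all Lipschitz maps $\tau\mapsto\varphi(\tau)\in\mathcal V$.

Take $\A(0)=\mathbf a$, and define $\E(0)\in\mathcal V$ by
\begin{equation}\label{init}
\langle\E(0),\varphi\rangle+\epsilon\langle\bD\E(0),\bD\varphi\rangle=\langle\mathbf e,\varphi\rangle\qquad\text{for all }\varphi\in\mathcal V .
\end{equation}
Conservation of the Hamiltonian and \eqref{init} give
\begin{equation}\label{en}
\|\E\|_2^2+\epsilon\|\bD\E\|_2^2+\|\B\|_2^2\le2\mathscr E(0),
\end{equation}
where $\mathscr E(0)$ is the energy of $(\mathbf a,\mathbf e)$. For fixed $\epsilon$, the Kato and Sobolev inequalities bound $\E$ in $L^6$. On bounded time intervals this bounds $\A$ in $L^6$, then $\E$ in $H^1$, and then $\A$ in $H^1$. So the regularized solution is global.

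\emph{Constraints.} Let $\xi\in H^2$, with $\xi|_\Gamma=0$ if $\theta=0$. The gauge transformations $\exp(s\xi)$ preserve $\mathbf a+\mathcal V$ and the Lagrangian. By Noether's theorem, $\pi(\bD\xi)$ is constant. By \eqref{init} and the constraints on the data,
\begin{equation}\label{noether}
\pi(\bD\xi)=0\qquad\text{at all times.}
\end{equation}
When $\theta=0$, the regularized solution also satisfies \eqref{W1} exactly. The first identity holds because $\partial_\tau\B=\curl_A\E$ and $\E\times\nu=0$. The second holds initially, and
\[
\tfrac d{d\tau}\langle\B,\bD\xi\rangle=\langle\E,[\B,\xi]\rangle+\langle\B,[\E,\xi]\rangle=0
\]
for every smooth $\xi$.

\emph{Passage to the limit.} Apply Lemma \ref{strip} to the regularized solutions, and call the results $A_\epsilon$. The statements \eqref{EL}, \eqref{en}, \eqref{noether} and \eqref{W1} are invariant under admissible gauge transformations. By \eqref{bounds}, along a sequence $\epsilon\to0$ we have $A_\epsilon\to A$ weakly-$*$ in $L^\infty H^1$ and $\A_\epsilon\to\A$ in $\mathcal C^0L^4$. Hence $\E_\epsilon$ and $\B_\epsilon$ converge weakly-$*$ to the curvature of $A$, and $\B_\epsilon(\tau)$ converges weakly in $L^2$, uniformly in $\tau$.

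For smooth $\varphi$ and $\xi$, the fields $\D_0\varphi$ and $\bD\xi$ are bounded in $L^\infty H^1$. By \eqref{en}, all terms in \eqref{EL} and \eqref{noether} with a factor $\epsilon$ are then $O(\epsilon^{1/2})$. For time-independent $\varphi$ supported away from $\Gamma$, \eqref{EL} shows that $\pi(\varphi)$ is uniformly Lipschitz. By the Arzel\`a--Ascoli theorem, $\E_\epsilon(\tau)$ also converges weakly in $L^2$, uniformly in $\tau$, and $\E(0)=\mathbf e$.

By Rellich's theorem, $\E_\epsilon$ and $\B_\epsilon$ thus converge strongly in $\mathcal C^0([0,T];H^1(\Sigma)')$. This allows us to pass to the limit in every product, including those containing the time component of $A_\epsilon$.

If $\theta=0$, the limits of \eqref{EL} and \eqref{noether} give \eqref{W2}, and \eqref{W1} persists. If $\theta\ne0$, then $V=-\sin\theta\,(\E-\kappa\B)$ and $U=\sin\theta\,(\B+\kappa\E)$, so these limits give \eqref{W1}. In that case \eqref{W2} follows from \eqref{W1} and the Bianchi identity, since $\sin\theta\,U=\B-\cos\theta\,V$ on $\Sigma$. Finally, \eqref{gauge}--\eqref{coer} and the energy inequality pass to the limit.
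\end{proof}

\subsection{Global solution}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{uhl} and Lemma \ref{prep}, data of energy at most $\mathscr E_1$ satisfy the hypotheses of Lemma \ref{exist} after a time-independent gauge transformation $h\in H^2$. The constant $R$ depends only on $\mathscr E_1$.

\emph{Uniqueness.} Take two solutions with the same data on a compact interval, and let $\mathscr E_1$ bound both energies there. Apply the same $h$ to both, followed by Lemma \ref{strip}. By Theorem \ref{holder}, the resulting solutions agree for a time $T(R)$. At that time their data agree up to an $H^2$ gauge transformation, so the argument can be repeated. The gauge transformations on successive strips match at the endpoints and form an admissible one. Negative times follow by time reversal. This proves (ii).

\emph{Existence.} Apply $h$, solve by Lemma \ref{exist}, and apply $h^{-1}$. The energy has not increased, so we can repeat this with the same time step, in both time directions. The fields $\A$ and $\psi$ match at the junctions. The pieces therefore form a global finite energy solution with $\mathscr E(\tau)\le\mathscr E(0)$.

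\emph{Conservation of energy and continuity.} Start the same construction from time $\tau$. By (ii) the new solution is gauge equivalent to the old one, so $\mathscr E(0)\le\mathscr E(\tau)$. Thus $\psi$ is weakly continuous with constant norm, and so belongs to $\mathcal C^0L^2$. On each strip, in the normalized gauge, $\A\in\mathcal C^0L^4$ and $\dv\A\in\mathcal C^0L^2$. Since $\curl\A=\B-\frac12[\A\times\A]$, we obtain $\A\in\mathcal C^0H^1$. This proves (i). Part (iv) follows from conservation of energy and Theorem \ref{uhl}.

\emph{Continuous dependence.} Let $\mathscr E_1$ bound the energies of all the data. Apply to every $\mathbf a_k$ the transformation which Theorem \ref{uhl} provides for $\mathbf a$, and then Lemma \ref{prep}. For large $k$ this gives transformations $h_k\to h$ in $H^2$ which prepare the data, with $R$ depending only on $\mathscr E_1$. By Theorem \ref{holder}, the distances $\dd_k$ between the normalized solutions tend to zero uniformly on $[0,T(R)]$.

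If $\tau_k\to\tau$, then $\psi_k(\tau_k)\to\psi(\tau)$ weakly in $L^2$, and the norms converge by conservation of energy. Hence $\psi_k\to\psi$ in $\mathcal C^0L^2$. Also $\A_k\to\A$ in $\mathcal C^0L^4$ and $\dv\A_k\to\dv\A$ in $\mathcal C^0L^2$, so $\A_k\to\A$ in $\mathcal C^0H^1$ as before. Undo $h_k$ and $h$, and repeat on the next strip. Each step applies to all but finitely many $k$, and for the exceptional $k$ we continue the solution by (i). This proves (iii).
\end{proof}

\subsection{Smooth solutions}
We need the following local result, whose proof is in the appendix.

\begin{lemma}\label{local}
Smooth compatible data have a unique maximal solution in the temporal gauge which is smooth on $[0,\tau_+)\times\Sigma$. If $\tau_+<\infty$, then $|\psi|$ is unbounded on this set.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{smooth}]
Consider the solution of Lemma \ref{local}. Its energy is conserved, and implicit constants below depend only on the energy. The fields $\psi_k=\D_0^k\psi$ satisfy \eqref{bc}, and
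\begin{equation}\label{comm}
\begin{gathered}
\D_0\psi_1=i\curl_A\psi_1+i[\E\times\psi],\qquad \dv_A\psi_1=-[\E\cdot\psi],\\
\D_0\psi_2=i\curl_A\psi_2+2i[\E\times\psi_1]+i[\D_0\E\times\psi].
\end{gathered}
\end{equation}
The boundary terms in the energy identities vanish by \eqref{bc}. Therefore
\begin{equation}\label{high}
\tfrac d{d\tau}X\la\|\psi\|_4^2,\qquad \tfrac d{d\tau}\|\psi_2\|_2\la\|\psi\|_3\|\psi_1\|_6 .
\end{equation}
These inequalities are gauge invariant. Starting from any time $\tau_0$, we may therefore use an $R$-normalized gauge on a strip of fixed width.

\emph{Elliptic estimates.} By \eqref{bc}, the extensions of $\psi$ and $\psi_1$ do not jump across $\Gamma$, so they lie in $H^1(\Sp)$. Since $\|\A\|_6\la1$, the Hodge decomposition and interpolation give
\begin{equation}\label{gaffney}
\|z\|_{H^1}\la\|\curl_Az\|_2+\|\dv_Az\|_2+\|z\|_2 .
\end{equation}
In particular $\|\psi\|_{H^1}+\|\bD\psi\|_2\la X$. The formula for $\B$, the equation $L_\A A_0=\dv\E$ and \eqref{bounds} give
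\[
\|A\|_{W^{1,p}}\la1+\|\psi\|_p+\|A\|_{2p}^2,\qquad p=3,4 .
\]
The case $p=3$ shows that the right side is finite for $p=4$. Since $\|A\|_8^2\la\|A\|_6^{3/2}\|A\|_{W^{1,4}}^{1/2}$, it follows that
\begin{equation}\label{W14}
\|A\|_{W^{1,4}}\la1+\|\psi\|_4\la X .
\end{equation}

\emph{Growth of $X$.} Let $X_0=X(\tau_0)$. Let $I$ be a compact interval starting at $\tau_0$, with $|I|\le\epsilon_2/\log X_0$, on which $X\le2X_0$. Take $M=X_0^4$ and $N=X_0^6$. By Bernstein's inequality,
\[
\|A\|_\infty\le\|P_{\le M}A\|_\infty+\|P_{>M}A\|_\infty\la\|A^{\lo}\|_\infty+M^{1/2}\|A^{\hi}\|_6+M^{-1/4}\|A\|_{W^{1,4}} .
\]
For small $\epsilon_2$, Lemma \ref{apriori} and \eqref{W14} give $\|A\|_{L^1(I;L^\infty)}\la1$.

Put $S=\int_I\|\psi\|_4^2\,d\tau$ and $f=f(A,\psi)$. Then $\|f\|_{L^1L^2}\la1$. From
\[
\|f\|_{H^1}\la\|A\|_\infty\|\psi\|_{H^1}+\|A\|_{W^{1,4}}\|\psi\|_4
\]
we get $\|f\|_{L^1H^1}\la X_0+S$. Now $(\partial_\tau-i\curl)\mathbb P\psi=\mathbb Pf$. By \eqref{str} with $q=p=4$ and interpolation,
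\[
\|\mathbb P\psi\|_{L^4L^4}\la\|\psi(\tau_0)\|_{H^{1/2}}+\|f\|_{L^1H^{1/2}}\la(X_0+S)^{1/2} .
\]
By \eqref{cf}, also $\|\psi^{\cf}\|_4\la\|\A\|_6\|\psi\|_{12/5}\la X_0^{1/4}$. Thus $S\la|I|^{1/2}(X_0+S)$, and for small $\epsilon_2$ we conclude that $S\la|I|^{1/2}X_0$. By \eqref{high},
\[
X\le\big(1+C|I|^{1/2}\big)X_0\qquad\text{on }I .
\]
After decreasing $\epsilon_2$, a continuity argument removes the assumption $X\le2X_0$. So over a step of length $\epsilon_2/\log X_0$, the function $\sqrt{\log X}$ increases by at most $C/\log X_0$. This is a fixed multiple of the length of the step. Summing over steps gives \eqref{growth} on $[0,\tau_+)$.

\emph{Continuation.} Suppose that $\tau_+<\infty$. Then $X$ is bounded. By \eqref{comm} and \eqref{gaffney},
\[
\|\psi_1\|_6\la\|\psi_2\|_2+X^2 .
\]
So \eqref{high} and Gr\"onwall's inequality bound $\|\psi_2\|_2$ and $\|\psi_1\|_6$ on $[0,\tau_+)$. Finally, \eqref{psi} and \eqref{W14} give
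\[
\|\psi\|_\infty\la\|\psi\|_{W^{1,4}}\la\|\psi_1\|_4+\|\A\|_\infty\|\psi\|_4\la\|\psi_1\|_6+X^2 .
\]
This contradicts Lemma \ref{local}. Negative times follow by time reversal, and the two halves join smoothly because they have the same Taylor series at $\tau=0$.
\end{proof}

\section{Appendix}

\subsection*{Proof of Lemma \ref{local}}
To make the boundary non-characteristic, we add two $\mathfrak g$-valued functions $p,q$ with zero initial values. For $\Psi=(U,V,p,q)$, consider
\begin{equation}\label{ext}
\begin{aligned}
\partial_\tau U&=-\curl_AV+\bD p,&\qquad \partial_\tau p&=\dv_AU,\\
\partial_\tau V&=\curl_AU+\bD q,&\partial_\tau q&=\dv_AV,
\end{aligned}
\end{equation}
where $\A=\mathbf a+\int_0^\tau(\cos\theta\,U-\sin\theta\,V)$. The boundary conditions are \eqref{bc} and $p|_\Gamma=0$. This system has the form $\partial_\tau\Psi=\mathcal M\Psi+\mathcal B(\A,\Psi)$, where $\mathcal B$ is bilinear and contains no derivatives. The operator $\partial_\tau-\mathcal M$ is symmetric hyperbolic with invertible boundary matrix. The boundary flux vanishes on the subspace defined by the boundary conditions, and this subspace has half the total dimension.

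Write $Q_\tau=[0,\tau]\times\Sigma$ and $|\Psi(\tau)|_k=\sum_{j\le k}\|\partial_\tau^j\Psi(\tau)\|_{H^{k-j}}$. We use the theorem of Rauch and Massey \cite{RM}. For such an operator, data in $H^k$ and a source $f\in H^k(Q_T)$ which are compatible to order $k-1$ give a solution in $\mathcal X_k=\bigcap_{j\le k}\mathcal C^j([0,T];H^{k-j})$, with
\begin{equation}\label{RM}
|\Psi(\tau)|_k\la|\Psi(0)|_k+\|f\|_{H^k(Q_\tau)} .
\end{equation}

The formal solution of \eqref{ext} is the formal Yang--Mills solution with $p=q=0$, so it satisfies the boundary conditions. Fix $k\ge3$. We iterate in a ball of those $\Psi\in\mathcal X_k$ whose time derivatives at $0$, up to order $k$, take the formal values. The linear problem at each step is then compatible, and its solution has the same time derivatives at $0$. The space $\mathcal X_k$ is an algebra, and $\|f\|_{H^k(Q_T)}\la T^{1/2}\|f\|_{\mathcal X_k}$. So \eqref{RM} gives a contraction for small $T$. Uniqueness follows from the $L^2$ energy estimate.

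Suppose $\Psi$ is bounded on a bounded time interval, so that $\A$ is bounded too. The Moser product estimate on $Q_\tau$ has uniform constants for $\tau$ in compact subsets of $(0,\infty)$. With \eqref{RM} it gives, for such $\tau$,
\[
|\Psi(\tau)|_k^2\le C_k+C_k\int_0^\tau|\Psi|_k^2 .
\]
Hence the solution continues for as long as $\Psi$ is bounded. Its lifespan is independent of $k$, so it is smooth.

It remains to recover the Yang--Mills equations. Let $\B$ be the magnetic field of $\A$, and put $W=\sin\theta\,U+\cos\theta\,V-\B$. Using $\dv_A\curl_AY=[\B\cdot Y]$ and $[Y\cdot Y]=0$, we obtain from \eqref{ext}
\begin{gather*}
\partial_\tau W=\sin\theta\,\bD p+\cos\theta\,\bD q,\\
\partial_\tau^2p-\dv_A\bD p=[W\cdot V],\qquad \partial_\tau^2q-\dv_A\bD q=-[W\cdot U].
\end{gather*}
On $\Gamma$ we have $p=0$ and $\nu\cdot\bD q=\nu\cdot(\partial_\tau V-\curl_AU)=0$. The initial values of $W$, $p$, $q$, $\partial_\tau p$ and $\partial_\tau q$ vanish. Gr\"onwall's inequality for
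\[
\|W\|_2^2+\|\partial_\tau(p,q)\|_2^2+\|\bD(p,q)\|_2^2+\|(p,q)\|_2^2
\]
gives $W=p=q=0$. Thus $\A$ solves \eqref{psi}--\eqref{bc}, and $|\Psi|=|\psi|$. Conversely, every smooth temporal gauge solution solves \eqref{ext} with $p=q=0$, which gives uniqueness. \qed

\end{document}
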